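# Submodular Minimization with Quasi-Polynomially Many Comparisons

Claude

*Autonomous unpublished manuscript*

**Abstract.** A comparison oracle for a set function $f$ reports only whether $f(A)$ is smaller than, equal to, or larger than $f(B)$. We show that every real-valued submodular function on $n$ elements can be minimized exactly with $2^{O(\log^8 n)}$ comparisons. To our knowledge, no $2^{o(n)}$ bound was known. Earlier algorithms require the function to be symmetric or to be linear in a small number of unknown weights. For integer-valued functions of range $M$, we also give an explicit algorithm with running time $n^{O(1)}2^{O(\log^4 M)}$.

## 1. Introduction

Let $V=[n]$. A function $f:2^V\to\mathbb R$ is *submodular* if $f(A)+f(B)\ge f(A\cup B)+f(A\cap B)$ for all $A,B$. Given an oracle for its values, it can be minimized in polynomial time [11]. The known algorithms do arithmetic with those values.

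We ask what is possible when only their order can be observed. The values cannot be recovered, even roughly. For example, the submodular functions $\max_{i\in A}w_i$ with $0<w_1<\dots<w_n$ all induce the same order.

### Previous results

- Cohen-Addad et al. [5], building on [13], minimize a *linear* objective with $m$ unknown weights over any set family using $\tilde O(m^2)$ comparisons, in possibly exponential time. This covers graph cuts. They raise the corresponding question for submodular objectives but do not treat it.
- Fox and Woodruff [8] find a nontrivial minimizer of a *symmetric* submodular function with $O(n^3)$ comparisons in polynomial time. They use an ordering of Iwata and Konno [12] whose guarantee relies on symmetry.
- Balcan, Vitercik and White [2] learn to predict comparisons approximately, which does not yield a minimizer. Sho and Ito [17] minimize approximately from noisy comparisons whose probabilities depend on the size of $f(A)-f(B)$. That oracle carries numerical information.

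For general submodular functions, we know of no earlier bound of $2^{o(n)}$ comparisons, even with unlimited computation.

### New results

**Theorem 1.** There is a randomized algorithm that, given a comparison oracle for any submodular $f:2^{[n]}\to\mathbb R$, makes $2^{O(\log^8 n)}$ comparisons and returns an exact minimizer with probability at least $2/3$.

There is no assumption on the size or precision of the values.

**Theorem 2.** Suppose also that $f$ is integer-valued and $\max f-\min f\le M$, for a known integer $M\ge2$. Then a minimizer can be found with probability at least $2/3$ using $n^2\,2^{O(\log^4M)}$ comparisons and $n^{O(1)}2^{O(\log^4M)}$ operations.

In Theorem 2, real arithmetic and draws from an exponential distribution have unit cost. In both theorems, the error probability can be reduced by repeating and keeping the best output.

Theorem 1 shows that general submodular minimization does not require exponentially many comparisons. We do not obtain a polynomial bound, and Theorem 1 bounds queries rather than time.

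### Approach and credit

Our approach resembles that of Chen, Deng, Gan and Li [4], who optimize against an unknown payoff matrix in a Stackelberg game. Their oracle never reveals a payoff. They fix relative scales using *reference pairs*, build a *surrogate* objective, and show that what cannot be calibrated is irrelevant.

Their unknown rescalings are affine, and their continuous strategy space lets them force exact ties. Here the rescaling is an arbitrary increasing function and the domain is discrete, so our two steps use different arguments.

1. Reference sets calibrate the values within a factor $1+1/\operatorname{polylog}n$, after guessing $\operatorname{polylog}n$ bits (Section 5).
2. The remaining error is monotone among sets with the same estimate. A random reweighting turns its effect into a divergence, which integration by parts controls (Sections 3 and 4).

We borrow several tools:

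- the minimax reduction to a Bayesian information argument [3, 16];
- the dyadic decomposition used for private counting [6];
- Baker–Pixley interpolation [1];
- the bound on geometric sequences of submodular values [9].

Describing low-valued sets by constraints on a few elements also appears in [10, 14, 15].

## 2. Preliminaries

A *lattice* is a nonempty family of sets closed under union and intersection. Write $\operatorname{lat}(\mathcal G)$ for the lattice generated by a family $\mathcal G$.

**Uncrossing.** Given sets $S_1,\dots,S_p$, let $C_t$ consist of the elements lying in at least $t$ of them. Repeatedly replacing two incomparable sets by their union and intersection shows that, for submodular $f$,
$$\sum_{t=1}^p f(C_t)\le\sum_{i=1}^p f(S_i).\tag{1}$$

**Generated lattices.** Let $s,t$ be two symbols outside $V$, and put
$$\operatorname{sep}(A)=(A\cup\{s\})\times((V\setminus A)\cup\{t\}).$$

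**Lemma 3.** Let $n\ge2$, let $f\ge0$ be submodular on $2^V$, and let $\mathcal G$ be a nonempty family.

(a) $A\in\operatorname{lat}(\mathcal G)$ if and only if $\operatorname{sep}(A)\subseteq\bigcup_{G\in\mathcal G}\operatorname{sep}(G)$.

(b) On $\operatorname{lat}(\mathcal G)$ we have $f\le n^2\max_{G\in\mathcal G}f(G)$.

(c) If $q>1$ and $f(A_i)>qf(A_{i+1})$ for $1\le i<\ell$, then $\ell\le(n+1)^2\lceil\log_q n^2\rceil$.

*Proof.* Both $\operatorname{sep}(A\cup B)$ and $\operatorname{sep}(A\cap B)$ lie in $\operatorname{sep}(A)\cup\operatorname{sep}(B)$. This gives one direction of (a). Conversely, for each $(i,j)\in\operatorname{sep}(A)$ choose $G_{ij}\in\mathcal G$ with $(i,j)\in\operatorname{sep}(G_{ij})$. Then $A=\bigcup_i\bigcap_jG_{ij}$.

This expression has $(|A|+1)(n-|A|+1)\le n^2$ terms. Since $f\ge0$, the value of a union or intersection is at most the sum of the values. This proves (b).

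For (c), keep every $\lceil\log_qn^2\rceil$-th set, starting with $A_1$. By (b), no kept set lies in the lattice generated by the later kept sets. By (a), each therefore has a pair that no later one has. There are only $(n+1)^2$ pairs. ∎

**Chains.** By Birkhoff's theorem, a lattice $\mathcal L\subseteq2^V$ is isomorphic to the family of down-sets of a partial order on $[m]$, for some $m\le n$. We use this identification in Sections 3 and 4, numbering the elements so that $1,\dots,m$ is a linear extension.

Put $e_A=(1,\mathbf 1_A)\in\mathbb R^{1+m}$, with coordinates $0,\dots,m$. For $x\in\mathbb R^{1+m}$, let $\pi=\pi(x)$ list $[m]$ by decreasing $x_i$, breaking ties by smaller index. Its *chain* is the sequence of prefixes $A_k=\{\pi(1),\dots,\pi(k)\}$, for $0\le k\le m$. If $x$ lies in the cone $\mathcal C$ generated by $\{e_A:A\in\mathcal L\}$, then its chain lies in $\mathcal L$.

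For a set function $h$, define the greedy vector $\nabla_\pi h$ by
$$(\nabla_\pi h)_0=h(\emptyset),\qquad(\nabla_\pi h)_{\pi(k)}=h(A_k)-h(A_{k-1}).$$
The Lovász extension is
$$\hat h(x)=\nabla_{\pi(x)}h\cdot x=\sum_{k=0}^m\big(x_{\pi(k)}-x_{\pi(k+1)}\big)h(A_k),\tag{2}$$
where $x_{\pi(0)}=x_0$ and $x_{\pi(m+1)}=0$. We set $h=0$ outside $\mathcal L$, so $\hat h$ is continuous and piecewise linear on $\mathbb R^{1+m}$.

The coefficients in (2) sum to $x_0$. Those with $0<k<m$ are always nonnegative, and all are nonnegative when $x\in\mathcal C$.

If $h$ is submodular on $\mathcal L$ and the chain of $\pi$ lies in $\mathcal L$, then Edmonds' inequality [7] holds:
$$\nabla_\pi h\cdot e_X\le h(X)\qquad(X\in\mathcal L).\tag{3}$$
To see this, sum $h(A_k)-h(A_{k-1})\le h(X\cap A_k)-h(X\cap A_{k-1})$ over all $k$ with $\pi(k)\in X$.

## 3. A smoothing inequality

We first describe a monotone function that is known only coarsely.

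**Lemma 4.** Let $J$ be an ordered index set with $|J|<2^D$. Let $(a_j)_{j\in J}$ be positive numbers taking at most $K$ distinct values. There are sets $\sigma(j)\subseteq J$ of size at most $D$, depending only on $(a_j)$, with the following property. Every nondecreasing $\phi$ with $a_j\le\phi(j)\le(1+\delta)a_j$ can be written as
$$\phi(j)=a_j\Big(1+\sum_{v\in\sigma(j)}c_v\Big),\qquad0\le c_v\le\delta,\qquad\sum_vc_v\le KD\delta.$$

*Proof.* Treat each class of indices with a common value $a$ separately, and renumber it $1,2,\dots$ in order. Put $\xi(i)=\phi(i)/a-1$ and $\xi(0)=0$. Then $\xi$ is nondecreasing with values in $[0,\delta]$.

Let $i'$ be $i$ with its lowest nonzero binary digit cleared. Set
$$c_i=\xi(i)-\xi(i'),\qquad\sigma(i)=\{i,i',i'',\dots\}\setminus\{0\}.$$
The sum over $\sigma(i)$ telescopes to $\xi(i)$. Intervals $(i',i]$ of equal length are disjoint, and there are at most $D$ lengths. So the coefficients of one class sum to at most $D\delta$. ∎

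Suppose that we are also given weights $\lambda_j(A)\ge0$ for $j\in J$ and $A\in\mathcal L$. Define
$$b(A)=\sum_j\lambda_j(A)a_j,\qquad h_v(A)=\sum_{j:\,v\in\sigma(j)}\lambda_j(A)a_j.\tag{4}$$
These functions do not depend on $\phi$, and they satisfy
$$\sum_j\lambda_j(A)\phi(j)=b(A)+\sum_vc_vh_v(A),\qquad h_v\ge0,\qquad\sum_vh_v\le Db.\tag{5}$$
The function $b$ is our surrogate, and the coefficients $c_v$ are what remains uncalibrated.

For a differentiable map $x:\mathbb R^J\to\mathbb R^{1+m}$, a point $z$ and an ordering $\pi$, define
$$\Lambda_{z,\pi}(x)=\nabla_\pi b\cdot x(z)-\sum_v\nabla_\pi h_v\cdot\partial_vx(z).$$
This is linear in $x$. From now on, the coordinates $z_v$ are independent exponential random variables with mean $2D$.

**Lemma 5.** Let $x$ be real-analytic, and suppose that $x$ and its first derivatives grow at most polynomially on $z\ge0$. Assume one of the following:

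(i) $x(z)\in\mathcal C$ for all $z\ge0$;

(ii) $\mathcal L=2^{[m]}$ and $b(\emptyset)=b([m])=0$.

Then
$$\mathbb E_z\,\Lambda_{z,\pi(x(z))}(x)\ \ge\ \tfrac12\,\mathbb E_z\,\hat b(x(z))\ \ge\ 0.$$

*Proof.* Put $H_v(z)=\hat h_v(x(z))$. In either case, (2) and (5) give $H_v\ge0$ and $\sum_vH_v(z)\le D\,\hat b(x(z))$.

Each difference $x_i(z)-x_j(z)$ is analytic, so it either vanishes identically or vanishes only on a closed null set. Hence $\pi=\pi(x(z))$ is locally constant almost everywhere. At such points, $\partial_vH_v=\nabla_\pi h_v\cdot\partial_vx$, and therefore
$$\Lambda_{z,\pi}(x)=\hat b(x(z))-\sum_v\partial_vH_v(z).$$

Each $H_v$ is locally Lipschitz with polynomial growth. Integration by parts in $z_v$ gives
$$\mathbb E\,\partial_vH_v=\frac{\mathbb E\,H_v-\mathbb E\big[H_v|_{z_v=0}\big]}{2D}\le\frac{\mathbb E\,H_v}{2D}.$$
Summing over $v$ proves the lemma. ∎

## 4. Comparisons with coarse estimates

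In Sections 4 and 5 we assume that $n$ exceeds a suitable absolute constant. Smaller instances are solved by exhaustive search. Set
$$U=n^3,\quad D=\lceil43\log_2n\rceil,\quad r=200D^3,\quad q=\frac{r+1}{r-1},\quad K=\lfloor\log_qU\rfloor,\quad\delta=q^2-1.$$
Then $r<n$ and $\delta\le5/r$. Since $\ln q\ge2/r$, we also have $K+2\le2r\ln n$.

Fix a known lattice $\mathcal L$. An *environment* consists of:

- a submodular function $F:\mathcal L\to[1,U]$ with $\min F=1$, accessible by comparisons;
- an *estimator*, which answers a request $A\in\mathcal L$ with an integer $k\in\{0,\dots,K\}$ such that $q^k\le F(A)\le q^{k+2}$.

The estimator is deterministic, but its answer may depend on earlier requests.

**Proposition 6.** There is a randomized strategy that makes at most $n^{43}$ comparisons and estimate requests and, in every environment, outputs $A\in\mathcal L$ with $F(A)\le16$ with probability at least $1/2$.

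*Proof.* There are finitely many deterministic strategies within this budget. The environments therefore fall into finitely many classes according to which strategies succeed. By the minimax theorem, it suffices to give, for each finitely supported prior on environments, a deterministic strategy that succeeds with probability at least $1/2$.

Fix such a prior, and let $X$ be a minimizer of $F$, chosen by a fixed rule. Let $\theta$ be uniform on $[1,U)$ and independent of the environment. The variable $\theta$ is never observed. All probabilities, entropies $H$ and mutual informations $I$ below are conditional on the observations so far, and use natural logarithms.

**Step 1: the strategy.** Maintain a pool $B_1,\dots,B_N$, initially empty, with $F(B_1)\le\dots\le F(B_N)$. Each pool set has a recorded estimate. Define
$$G=\#\{j:F(B_j)\le\theta\},\qquad Z_A=\#\{j:F(B_j)\le F(A)\},\qquad Y_A=\mathbf 1[\theta<F(A)].$$
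The position $Z_A$ can be observed by binary search. Any other information from that search is discarded.

Let $\beta=n^{-20}$. Repeat the first applicable rule:

- *Probe.* If some $A\in\mathcal L$ has $I(X,G;Z_A)>\beta$, observe $Z_A$.
- *Insert.* If some $A\in\mathcal L$ has $I(X;Y_A\mid G,Z_A)>\beta$, observe $Z_A$, request an estimate for $A$, and insert $A$ after position $Z_A$.
- *Stop.* Output a set minimizing $\mathbb E\,F(A)$.

**Step 2: the strategy stops quickly.** Consider the nonnegative potential
$$\Phi=H(X,G)+\frac2\beta H(X\mid G).$$
Initially $\Phi\le3n/\beta$. In expectation, a probe lowers the first term by more than $\beta$ and does not raise the second.

An insertion replaces $G$ by $G'=G+1-Y_A$. This raises the first term by at most $\ln2$ in expectation. Moreover, $Y_A=1$ exactly when $G'\le Z_A$, so $(G',Z_A)$ determines $(G,Y_A)$. The expected new value of $H(X\mid G')$ is therefore at most
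$$H(X\mid G,Z_A,Y_A)<H(X\mid G)-\beta.$$

Thus every probe or insertion lowers $\Phi$ by at least $\beta$ in expectation. The expected number of steps is at most $3n/\beta^2=3n^{41}$.

Cut the strategy off after $n^{42}$ steps, with an arbitrary output. This happens with probability at most $3/n$. The cutoff ensures $N+2<2^D$ and keeps the number of queries below $n^{43}$.

It remains to show that $\min_A\mathbb E\,F(A)\le4$ whenever the Stop rule applies. Markov's inequality then gives success probability at least $\frac34(1-3/n)\ge\frac12$. Fix a history at which the Stop rule applies.

**Step 3: every set behaves like a mixture of pool sets.** Put
$$\Psi_X(A)=\mathbb E[F(A)\mid X],\qquad\phi_X(j)=\Psi_X(B_j),\qquad\phi_X(0)=1,\qquad\phi_X(N+1)=U.$$
Each $\Psi_X$ is submodular with $\Psi_X(X)=1$, and each $\phi_X$ is nondecreasing. Since $\theta$ is still uniform and independent,
$$\Pr[G=i\mid X]=\frac{\phi_X(i+1)-\phi_X(i)}{U-1},\qquad\Psi_X(A)=1+(U-1)\Pr[Y_A=1\mid X].$$

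Fix $A$, and let $P$ be the law of $(X,G,Z_A,Y_A)$. Given $G=i$ and $Z_A=j$, the probability that $Y_A=1$ is $1$ if $i<j$, is $0$ if $i>j$, and is some $t_j\in[0,1]$ if $i=j$. Use this rule also for pairs $(i,j)$ of probability zero, choosing $t_j$ arbitrarily if necessary. Define
$$Q(x,i,j,y)=P(x,i)\,P(j)\,P(y\mid i,j).$$
Because neither of the first two rules applies,
$$\mathrm{KL}(P\|Q)=I(X,G;Z_A)+I(X;Y_A\mid G,Z_A)\le2\beta.$$
By Pinsker's inequality, $P$ and $Q$ have total variation distance at most $\sqrt\beta$. They have the same marginal on $X$. Also,
$$\tilde\Psi_X(A):=1+(U-1)\,Q(Y_A=1\mid X)=\sum_jP(j)\big[(1-t_j)\phi_X(j)+t_j\phi_X(j+1)\big].$$
Thus $\tilde\Psi_X(A)=\sum_j\lambda_j(A)\phi_X(j)$ for a probability vector $\lambda(A)$ that does not depend on $X$.

Write $\varepsilon_X=\tilde\Psi_X-\Psi_X$, so that $|\varepsilon_X|\le U$. For every $A\in\mathcal L$ we obtain
$$\mathbb E_X|\varepsilon_X(A)|\le U\sqrt\beta=n^{-7},\qquad\mathbb E_X\,\varepsilon_X(A)^2\le n^{-4}.\tag{6}$$

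**Step 4: reweighting.** Let $a_j=q^k$, where $k$ is the estimate recorded for $B_j$, and let $a_0=1$ and $a_{N+1}=U$. These numbers take at most $K+2$ values, and $a_j\le\phi_X(j)\le(1+\delta)a_j$ for every $X$ in the support.

Apply Lemma 4 to each $\phi_X$, and define $b$ and $h_v$ by (4). Then
$$\tilde\Psi_X=b+\sum_vc_v(X)h_v,$$
and
$$(2D)^2\sum_vc_v(X)^2\le4D^3(K+2)\delta^2\le\frac{200D^3\ln n}{r}=\ln n.$$

Take $z$ independent of $X$, and define
$$w_X(z)=\prod_v\big(1+2Dc_v(X)\big)e^{-c_v(X)z_v},\qquad x(z)=\mathbb E_X\big[w_X(z)\,e_X\big].$$
For every $X$, we have $\mathbb E_zw_X=1$ and
$$\mathbb E_zw_X^2=\prod_v\frac{(1+2Dc_v(X))^2}{1+4Dc_v(X)}\le\exp\Big((2D)^2\sum_vc_v(X)^2\Big)\le n.\tag{7}$$

Let $\pi=\pi(x(z))$, with chain $A_0,\dots,A_m$. This chain lies in $\mathcal L$ and depends only on $z$. Since $-\partial_vx=\mathbb E_X[c_v(X)w_Xe_X]$,
$$\Lambda_{z,\pi}(x)=\mathbb E_X\big[w_X\,\nabla_\pi\tilde\Psi_X\cdot e_X\big].$$

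In $\nabla_\pi h\cdot e_X$, each value $h(A_k)$ has coefficient $0$ or $\pm1$. Applying (3) to $\Psi_X$ therefore gives
$$\nabla_\pi\tilde\Psi_X\cdot e_X\le1+\sum_{k=0}^m|\varepsilon_X(A_k)|.$$
By Cauchy–Schwarz, (6) and (7),
$$\mathbb E_z\Lambda_{z,\pi}(x)\le1+(n+1)\sqrt n\,n^{-2}\le\tfrac32.$$

On the other hand, $x$ satisfies case (i) of Lemma 5, and $\mathbb E_zx_0(z)=1$. By (2),
$$\mathbb E_z\Lambda_{z,\pi}(x)\ge\tfrac12\,\mathbb E_z\hat b(x(z))\ge\tfrac12\min_{A\in\mathcal L}b(A).$$
So some $A\in\mathcal L$ has $b(A)\le3$. Since $\tilde\Psi_X\le(1+\delta)b$, this set satisfies
$$\mathbb E\,F(A)\le3(1+\delta)+n^{-7}\le4.\qquad∎$$

## 5. Calibration and the proof of Theorem 1

Subtracting a constant changes no comparison, so assume $\min f=0$.

A *pattern* is a pair $(W,Z)$ with $Z\subseteq W\subseteq V$ and $|W|=r$. A set $A$ *matches* it if $A\cap W=Z$. The number of patterns is $p\le(2n)^r$.

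The algorithm maintains a *table* with one matching set $T(W,Z)$ for each pattern. Initially $T(W,Z)=Z$. Write $T_A(W)=T(W,A\cap W)$. Call $A$ *improving* if $f(T_A(W))>qf(A)$ for some $W$.

### 5.1 Ladders

The next lemma links every set to the table without large upward jumps in value.

**Lemma 7.** Given $A\subseteq V$, a deterministic procedure using $n^{O(r)}$ comparisons finds sets $P_0,\dots,P_\ell=A$, with $\ell\le n$, such that $P_0=T_A(W)$ for some $W$ and $f(P_{i+1})\le qf(P_i)$ for all $i$.

We call this sequence the *ladder* of $A$.

*Proof.* For $0\le k\le n-r$ and each $r$-element set $W\subseteq\{k+1,\dots,n\}$, we construct a set $S(k,W)$ that agrees with $A$ on $[k]\cup W$. Start with $S(0,W)=T_A(W)$.

For $k\ge1$, put $W^+=W\cup\{k\}$. The *parents* of $S(k,W)$ are the $r+1$ sets $S(k-1,W^+\setminus\{i\})$ for $i\in W^+$. On each element of $[k]\cup W$, at most one parent disagrees with $A$.

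Let $C_t$ consist of the elements lying in at least $t$ parents. Then each of $C_2,\dots,C_r$ agrees with $A$ on $[k]\cup W$. Let $S(k,W)$ be one of these $r-1$ sets with least value. By (1) and $f\ge0$,
$$(r-1)\,f(S(k,W))\le(r+1)\max_{\text{parents }S'}f(S').$$

Finally, $S(n-r,\{n-r+1,\dots,n\})=A$. Starting there, repeatedly move to a parent of largest value, and reverse the resulting sequence. Break all ties by a fixed rule. There are at most $n^{r+1}$ states, each costing $O(r)$ comparisons. ∎

### 5.2 Finding an improving set

**Lemma 8.** With $n^{O(rK)}$ comparisons, one can produce a list of $n^{O(rK)}$ sets with the following property. If the table contains no minimizer, then the list contains an improving set with probability at least $1/2$.

*Proof.* Sort the table. We describe a procedure that needs a short advice string, and then try every string.

**The lattice.** For each pattern $(W,Z)$, let $\mathcal G_{W,Z}$ consist of the table sets of value at most $f(T(W,Z))$. Put
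$$\mathcal L_{W,Z}=\{A\in\operatorname{lat}(\mathcal G_{W,Z}):A\cap W=Z\}.$$
This is a lattice, and the algorithm knows it.

For the analysis, assume that the table contains no minimizer, and fix a minimizer $X$. Choose $W^*$ maximizing $f(T_X(W))$, and let $\tau=f(T_X(W^*))>0$. Put $\mathcal L=\mathcal L_{W^*,X\cap W^*}$.

Every $T_X(W)$ has value at most $\tau$, and $r\ge2$. So Lemma 3(a) gives $X\in\mathcal L$. By Lemma 3(b), $f\le n^2\tau$ on $\mathcal L$. Hence
$$F=1+32f/\tau$$
maps $\mathcal L$ into $[1,U]$ and has minimum $1$ there.

Any $A\in\mathcal L$ with $F(A)\le16$ is improving, because $f(A)<\tau/2$ and $f(T_A(W^*))=\tau$. To apply Proposition 6, we need only an estimator.

**The estimator.** For all $A\subseteq V$, define
$$\kappa(A)=\min\{K,\lfloor\log_qF(A)\rfloor\}.$$
This is a nondecreasing function of $f(A)$, and
$$f(B)\le qf(A)\quad\Longrightarrow\quad\kappa(B)\le\kappa(A)+1.\tag{8}$$
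For $A\in\mathcal L$, we have $q^{\kappa(A)}\le F(A)<q^{\kappa(A)+1}$.

On a request $A\in\mathcal L$, compute its ladder $P_0,\dots,P_\ell$ and append it to a log. For $0\le k\le K$, let the *reference set* $R_k$ be the first set in the log with $\kappa=k$, if there is one. Put
$$k^*=\max\Big(\{0,\ \kappa(P_0)-1\}\cup\{k:R_k\text{ exists and }f(R_k)\le f(A)\}\Big).$$

We claim that if $A$ is not improving, then
$$\kappa(A)-1\le k^*\le\kappa(A).\tag{9}$$
Such an $A$ has $f(P_0)\le qf(A)$, so the upper bound follows from (8) and monotonicity.

The lower bound is immediate if $\kappa(A)\le\kappa(P_0)$. Otherwise, by (8), the ladder contains a set with $\kappa=\kappa(A)-1$. Then $R_{\kappa(A)-1}$ exists and has smaller value than $A$. This proves (9).

Define the *ideal estimator* to answer $k^*$ when $A$ is not improving, and $\kappa(A)$ when it is. By (9), this estimator and $F$ form an environment. The environment does not depend on the random choices of the strategy.

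**The advice.** For each pattern, draw one deterministic strategy from the distribution that Proposition 6 provides for $\mathcal L_{W,Z}$. Consider the run of the strategy for $\mathcal L$ against the ideal estimator. With probability at least $1/2$, it outputs an improving set.

The numbers $k^*$ in this run can be computed from comparisons and the following advice:

1. The pattern $(W^*,X\cap W^*)$. There are $p$ possibilities.
2. The values of $\kappa$ on the table. They are nondecreasing in sorted order, so there are at most $(p+1)^K$ possibilities.
3. For each $k$, the position of $R_k$ in the final log, or the fact that it never appears. The log has fewer than $n^{45}$ entries, so there are at most $n^{45(K+1)}$ possibilities.

For every advice string, run the drawn strategy for its pattern. Answer each estimate request with the value of $k^*$ computed from that string. List all requested sets and all outputs. Each strategy is a decision tree of bounded depth, so it halts within budget even on wrong advice.

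With the correct string, the simulation agrees with the ideal run until an improving set is requested. If that happens, the list contains an improving set. If it does not, the list contains the output of the ideal run.

There are $n^{O(rK)}$ strings, and each simulation uses $n^{O(r)}$ comparisons. ∎

### 5.3 Proof of Theorem 1

Work in rounds. In each round, apply Lemma 8. Then replace each table entry by the best matching set in the list, if that set has smaller value.

If the list contains an improving set, the value of some entry falls by a factor greater than $q$. By Lemma 3(c), this can happen in at most
$$L=p\,(n+1)^2\lceil\log_qn^2\rceil=n^{O(r)}$$
rounds in total.

Until the table contains a minimizer, each round finds an improving set with conditional probability at least $1/2$. The expected number of rounds until the table contains a minimizer is therefore at most $2L$. Run $6L$ rounds and return the best table entry. By Markov's inequality, it is a minimizer with probability at least $2/3$.

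Since $r=O(\log^3n)$ and $K=O(\log^4n)$, the total number of comparisons is $n^{O(rK)}=2^{O(\log^8n)}$. ∎

## 6. Proof of Theorem 2

For integer-valued functions, Lemma 5 leads directly to a perceptron algorithm. In this section $\mathcal L=2^V$, and the parameters are
$$D=\lfloor\log_2M\rfloor+1,\qquad\delta=\frac1{8D},\qquad K=1+\lfloor\log_{1+\delta}M\rfloor=O(D^2),$$
$$\Delta=3M^2,\qquad\gamma=e^{-KD},\qquad d=\lceil\log_2(4\Delta/\gamma^2)\rceil=O(D^3).$$

**Phases.** Maintain reference sets $B_0,\dots,B_N$ with strictly increasing values, so $N\le M$. Initially they represent the values $f(\emptyset)$ and $f(V)$. Call a set *new* if its value is not represented. Binary search classifies any set with $O(D)$ comparisons.

Each phase searches for a new set and adds it to the references. If a phase finds none, return $B_0$. There are at most $M+1$ phases. We analyze a phase in which $B_0$ is not optimal. Let $X$ be a minimizer.

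**The surrogate.** Put $g(A)=f(A)-f(B_0)$ for $A\ne\emptyset,V$, and put $g(\emptyset)=g(V)=0$. Lowering the values at $\emptyset$ and $V$ preserves submodularity, so $g$ is submodular. Also $X\ne\emptyset,V$, so $g(X)\le-1$.

For $j\in[N]$, let $\phi(j)=f(B_j)-f(B_0)\in[1,M]$. Let $a_j$ be $\phi(j)$ rounded down to a power of $1+\delta$. This sequence is nondecreasing, so it has at most $(M+1)^K=2^{O(D^3)}$ possibilities. The algorithm tries them all, and we analyze the correct one.

Set $\lambda_j(A)=1$ if $A\ne\emptyset,V$ and $f(A)=f(B_j)$, and set $\lambda_j(A)=0$ otherwise. The functions $b$ and $h_v$ from (4) can be evaluated by comparisons, and they vanish at $\emptyset$ and $V$.

Let $c$ be the unknown coefficient vector from Lemma 4. Then $\tilde g=b+\sum_vc_vh_v$ equals $g$ on all sets that are not new, and equals zero on new sets.

Along any chain, $f$ changes at most $2M$ times. Indeed, let $S$ be the set of elements with positive increment. By (3), the positive increments sum to at most $f(S)-f(\emptyset)\le M$. The absolute values of the negative increments then sum to at most $f(S)-f(V)\le M$.

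Each of $b$, $h_v$ and $\tilde g$ takes values in $[0,M]$ and changes at most $2M+2$ times along a chain. So all their greedy vectors have $\ell_1$-norm at most $\Delta$.

**The iteration.** Consider polynomial maps
$$x(z)=\sum_{|\alpha|\le d}x_\alpha\frac{z^\alpha}{\alpha!},\qquad x_\alpha\in\mathbb R^{1+n},$$
with the Euclidean inner product on their coefficients. There are at most $(M+1)^d=2^{O(D^4)}$ multi-indices. Identify the linear functional $\Lambda_{z,\pi}$ with its coefficient vector.

Start from $x^{(0)}=0$. At step $t$, draw a fresh $z$, put $\pi=\pi(x^{(t)}(z))$, classify the sets in its chain, and set
$$x^{(t+1)}=x^{(t)}-\Lambda_{z,\pi}.$$
Record any new sets, but keep the references fixed during the run.

**The iterates grow slowly.** For $|\alpha|\le d$,
$$\mathbb E\Big(\frac{z^\alpha}{\alpha!}\Big)^2=\prod_v\binom{2\alpha_v}{\alpha_v}(2D)^{2\alpha_v}\le(4D)^{2d}.$$
Hence $\mathbb E\|\Lambda_{z,\pi}\|^2\le\Gamma^2$, where
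$$\Gamma=\Delta(M+1)^{1+d/2}(4D)^d=2^{O(D^4)}.$$
By case (ii) of Lemma 5, $\mathbb E[\Lambda_{z,\pi}(x^{(t)})\mid x^{(t)}]\ge0$. Expanding the square at each step gives
$$\mathbb E\|x^{(t)}\|^2\le t\,\Gamma^2.\tag{10}$$

**The iterates drift unless new sets appear.** Put $s=c\cdot z\ge0$ and $p_k(s)=\sum_{i=0}^k(-s)^i/i!$. For the analysis only, define
$$x^*(z)=p_d(s)\,e_X.$$
Its coefficients are $(-c)^\alpha e_X$, so $\|x^*\|^2\le\rho^2:=(n+1)(M+1)^d$. Since $p_d'=-p_{d-1}$,
$$\Lambda_{z,\pi}(x^*)=p_{d-1}(s)\,\nabla_\pi\tilde g\cdot e_X+\frac{(-s)^d}{d!}\,\nabla_\pi b\cdot e_X.$$

Let $\mathcal N$ be the event that the chain contains a new set. Outside $\mathcal N$, inequality (3) gives $\nabla_\pi\tilde g\cdot e_X\le g(X)\le-1$. Using $|p_{d-1}(s)-e^{-s}|\le s^d/d!$, we get
$$\Lambda_{z,\pi}(x^*)\le-e^{-s}+2\Delta\,\mathbf 1_{\mathcal N}+2\Delta\,\frac{s^d}{d!}.$$

Lemma 4 gives $2Dc_v\le1/4$ and $2D\sum_vc_v\le KD/4$. Consequently,
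$$\mathbb E\,e^{-s}\ge e^{-\mathbb Es}\ge\gamma,\qquad\mathbb E\,e^{2s}=\prod_v(1-4Dc_v)^{-1}\le e^{8D\sum_vc_v}\le\frac1\gamma.$$
Since $s^d/d!\le2^{-d}e^{2s}$, the choice of $d$ yields, at every step,
$$\mathbb E\,\Lambda_{z,\pi}(x^*)\le-\gamma/2+2\Delta\Pr[\mathcal N].\tag{11}$$

**Conclusion.** Run $t^*=\lceil(4\rho\Gamma/\gamma)^2\rceil=n\,2^{O(D^4)}$ steps. Let $\nu\le t^*$ count the steps that meet a new set. By (10) and (11),
$$\frac{\gamma t^*}2-2\Delta\,\mathbb E\nu\ \le\ \mathbb E\langle x^{(t^*)},x^*\rangle\ \le\ \rho\Gamma\sqrt{t^*}\ \le\ \frac{\gamma t^*}4.$$
Thus $\Pr[\nu>0]\ge\mathbb E\nu/t^*\ge\gamma/(8\Delta)$.

Repeating the run $O((\Delta/\gamma)\log M)=2^{O(D^3)}$ times makes the phase fail with probability at most $1/(3(M+1))$. A union bound over the phases gives success probability at least $2/3$.

Over all phases, guesses and repetitions, there are $n\,2^{O(D^4)}$ steps. Each uses $O(nD)$ comparisons and $n^{O(1)}2^{O(D^4)}$ operations. ∎

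## 7. What remains open

We do not know whether polynomially many comparisons suffice for every submodular function. Proposition 6 already uses polynomially many queries, so the superpolynomial cost in Theorem 1 comes from the table and the advice used for calibration. We also do not know whether quasi-polynomial running time is possible for arbitrary real values.
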